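\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}


\begin{document}

\title[$p$-Sidon sets and restriction]{Restriction Theory for $p$-Sidon Sets, the $\Lambda(q)$ Property, and Applications to Uncertainty Principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact abelian group. A set $E$ of characters is $p$-Sidon, $1\le p<2$, if $\|\widehat f\|_{\ell^p}\le C\|f\|_\infty$ for all trigonometric polynomials $f$ with spectrum in $E$. Rudin proved that $1$-Sidon sets are $\Lambda(q)$ sets for every finite $q$. For $p>1$, it has been an open problem whether a $p$-Sidon set must be $\Lambda(q)$ for even one $q>1$.

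We solve this problem for $1<p<4/3$. Such a set is $\Lambda(q)$ for every finite $q$, and
$$\|f\|_q\le C_\epsilon\, q^{\frac{p}{2(2-p)}+\epsilon}\|f\|_2,\qquad q\ge2.$$
For $4/3\le p<2$ we prove the $\Lambda(q)$ inequality with a loss of a power of $\log n$, where $n$ is the number of terms of $f$. The classical estimate loses a power of $n$. The proofs turn a weak restriction estimate into an entropic uncertainty principle, and then use that principle to improve the restriction estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the question of whether $p$-Sidon sets are $\Lambda(q)$ sets. Our proofs involve a link between restriction estimates and uncertainty principles. Iosevich and Mayeli \cite{IM} showed that a restriction estimate for a set of frequencies strengthens the uncertainty principle on that set. They also showed that such an estimate follows from a bound on additive coincidences, provided the bound holds for all subsets.

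Two steps of our argument resemble these implications. A $p$-Sidon set satisfies a weak restriction estimate, and we convert it into an uncertainty principle for Shannon entropy. Applied to conditional distributions, this principle shows that a typical sum of independent elements of the set has few representations, whatever their distribution. From there we return to a much stronger restriction estimate. The last step is the difficult one, because an $L^q$ norm may be dominated by sums that are far from typical. We carry it out with no loss when $p<4/3$. When $4/3\le p<2$ we lose a power of a logarithm, so in that range we do not settle the problem.

Section \ref{prelim} recalls the problem and the earlier work. Section \ref{main} states our results, and Section \ref{applications} gives their consequences for supports and for signal recovery. The main proofs are in Section \ref{proofs}.

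\section{Preliminaries}\label{prelim}

\subsection{$p$-Sidon sets, restriction, and the $\Lambda(q)$ property}
Let $G$ be a compact abelian group with normalized Haar measure. We write its dual $\Gamma$ additively and denote by $\chi_s$ the character given by $s\in\Gamma$. For $q>1$, a set $E\subset\Gamma$ is a $\Lambda(q)$ set if $\|f\|_q\le C\|f\|_1$ for all trigonometric polynomials with spectrum in $E$. For $q>2$ this is equivalent to $\|f\|_q\le C\|f\|_2$. By duality, it is also equivalent to the restriction estimate $\|\widehat g\|_{\ell^2(E)}\le C\|g\|_{q'}$.

Rudin \cite{Ru} proved that $\|f\|_q\le C\sqrt q\,\|f\|_2$ on Sidon sets. The study of $p$-Sidon sets began with Bo\.zejko and Pytlik \cite{BP} and Edwards and Ross \cite{ER}. For these sets Rudin's argument gives only
\begin{equation}\label{classical}
\|f\|_q\le C\sqrt q\,\|\widehat f\|_{\ell^r},\qquad r=\frac{2p}{3p-2},
\end{equation}
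and $r<2$ as soon as $p>1$. The standard examples lie in sums of boundedly many independent sets. They are $\Lambda(q)$ by Bonami's inequality \cite{Bo}, and Blei \cite{Bl} determined the growth of their constants. Whether a general $p$-Sidon set is $\Lambda(q)$ for some $q>1$ is recorded as an open problem by Li, Queff\'elec and Rodr\'iguez-Piazza \cite{LQR}. We know of no earlier answer for any $p\in(1,2)$.

We shall use \eqref{classical} only for the polynomials $D_A=\sum_{s\in A}\chi_s$.

\begin{definition}
Let $\alpha\ge1$. A nonempty set $E\subset\Gamma$ satisfies $(R_\alpha)$ with constant $K$ if
\begin{equation}\label{R}
\|D_A\|_q\le K\sqrt q\,|A|^{1-\frac1{2\alpha}}\qquad\text{for all finite }A\subset E\text{ and all }q\ge2.
\end{equation}
\end{definition}

\emph{A $p$-Sidon set satisfies $(R_\alpha)$ with $\alpha=p/(2-p)$.} Indeed, given signs $(\epsilon_s)_{s\in A}$, duality provides a measure of norm at most $C|A|^{1-1/p}$ whose Fourier coefficients on $A$ are the $\epsilon_s$. Convolving with it gives $\|D_A\|_q\le C|A|^{1-1/p}\|\sum_A\epsilon_s\chi_s\|_q$. Averaging over the signs and using Khintchine's inequality gives \eqref{R}. Note that $p<4/3$ corresponds to $\alpha<2$.

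\begin{remark}\label{rider}
Extending Pisier's work on Sidon sets \cite{Pi}, Rodr\'iguez-Piazza \cite{RP} showed that $(R_\alpha)$ characterizes the $p$-Rider sets. It holds exactly when every finite $A\subset E\setminus\{0\}$ has a subset of size at least $c|A|^{1/\alpha}$ whose subset sums are distinct. Our theorems therefore apply to these sets too. The proofs do not use this characterization.
\end{remark}

If $E$ satisfies $(R_\alpha)$ with constant $K$, then $E\cup(-E)$ does so with constant $2K$. In the proofs we may therefore assume that $E=-E$. The letters $C,c$ denote positive constants depending only on $\alpha$, $K$ and the auxiliary exponents $\beta,\gamma$ below. They never depend on the group.

\subsection{Entropy}
All random variables take finitely many values, and logarithms are natural. We write $H$ for entropy, $I$ for mutual information and $D(\cdot\|\cdot)$ for relative entropy. We often use the data processing inequality in the form
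\begin{equation}\label{noise}
H(Y\mid V)\le H(Y\mid V+N)\qquad\text{if $N$ is independent of $(Y,V)$.}
\end{equation}

For a finitely supported probability measure $\xi$ on $\Gamma$, put
$$F_\xi=\sum_x\sqrt{\xi(x)}\,\chi_x,$$
so that $\|F_\xi\|_2=1$. Differentiating the Hausdorff--Young inequality at the exponent $2$ gives Hirschman's uncertainty principle \cite{Hi},
\begin{equation}\label{hirschman}
\int_G|F_\xi|^2\log|F_\xi|^2\le H(\xi).
\end{equation}
Also, if $Y_1,\dots,Y_k$ are independent with laws $\xi_1,\dots,\xi_k$ and sum $W$, then
\begin{equation}\label{multiplicity}
H(Y_1,\dots,Y_k\mid W)\le\log\int_G|F_{\xi_1}\cdots F_{\xi_k}|^2.
\end{equation}
To see this, write $Y=(Y_1,\dots,Y_k)$. By Plancherel's identity the integral equals
$$\sum_w\PP(W=w)\Big(\sum_y\sqrt{\PP(Y=y\mid W=w)}\Big)^2.$$
By Jensen's inequality the square is at least $e^{H(Y\mid W=w)}$, and a second application gives \eqref{multiplicity}.

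\section{Sharper restriction estimates}\label{main}

\subsection{The range $p<4/3$}

\begin{theorem}[The $\Lambda(q)$ property]\label{lambda}
Suppose that $E$ satisfies $(R_\alpha)$, and let $\alpha<\gamma<2$. Then every trigonometric polynomial $f$ with spectrum in $E$ satisfies
\begin{equation}\label{lambdaeq}
\|f\|_q\le Cq^{\gamma/2}\|f\|_2,\qquad q\ge2.
\end{equation}
In particular, every $p$-Sidon set with $p<4/3$ is a $\Lambda(q)$ set for all finite $q$.
\end{theorem}

\begin{remark}
There is a converse. If \eqref{lambdaeq} holds for some $\gamma\ge1$, then $\|D_A\|_q$ is at most both $Cq^{\gamma/2}|A|^{1/2}$ and $|A|$. The geometric mean of these bounds, with weights $1/\gamma$ and $1-1/\gamma$, gives $(R_\gamma)$. So for every set $E$, the infimum of the admissible $\alpha$ in \eqref{R} equals the infimum of the admissible $\gamma\ge1$ in \eqref{lambdaeq}, as soon as either is less than $2$.
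\end{remark}

\subsection{The full range $p<2$}

\begin{theorem}[The $\Lambda(q)$ property up to logarithms]\label{logs}
Suppose that $E$ satisfies $(R_\alpha)$ for some finite $\alpha$.
\begin{itemize}
\item[i)] If $g_1,g_2$ are trigonometric polynomials with arbitrary frequencies, each having at most $m\ge2$ terms, then
$$\|\widehat{g_1g_2}\|_{\ell^2(E)}\le C(\log 2m)^C\|g_1\|_2\|g_2\|_2.$$
\item[ii)] If $f$ has spectrum in a nonempty finite set $A\subset E$, then
$$\|f\|_q\le C\big(q\log(2|A|)\big)^C\|f\|_2,\qquad q\ge2.$$
\end{itemize}
\end{theorem}

\begin{corollary}\label{fullrange}
Let $E$ be a $p$-Sidon set with $p<2$. For all $1\le r<2\le q<\infty$ there is a constant $C_{q,r}$ such that
$$\|f\|_q\le C_{q,r}\|\widehat f\|_{\ell^r}$$
for all trigonometric polynomials with spectrum in $E$. Equivalently, the Fourier transform maps $L^t(G)$ to $\ell^b(E)$ for all $t>1$ and $b>2$.
\end{corollary}

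\begin{proof}
Order the coefficients by decreasing modulus, and let $f_j$ consist of the terms with rank in $[2^j,2^{j+1})$. Then $\|f_j\|_2\le2^{j(1/2-1/r)}\|\widehat f\|_{\ell^r}$. Apply Theorem \ref{logs} ii) to each $f_j$ and sum.
\end{proof}

\begin{remark}
The endpoint $r=2$ is the $\Lambda(q)$ property, and this is what we have not proved for $p\ge4/3$. To measure the gain, consider the additive energy $\|D_A\|_4^4$, which counts the solutions of $a+b=a'+b'$ in $A$. The classical bound \eqref{R}, combined with $\|D_A\|_2^2=|A|$, shows that it is at most $C|A|^{3-1/\alpha}\log(2|A|)$. Theorem \ref{logs} gives $C|A|^2(\log(2|A|))^C$, and the trivial solutions already number at least $|A|^2$.
\end{remark}

\subsection{An entropic uncertainty principle}
Both theorems rest on the next two statements, which hold for every finite $\alpha$. The first says that a distribution of small entropy cannot be stable under many shifts from $E$.

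\begin{proposition}[Uncertainty principle via restriction]\label{UP}
Suppose that $E$ satisfies $(R_\alpha)$. Let $X,Z$ be random variables in $\Gamma$ such that $S=Z-X$ takes values in $E$. Then
$$H(S)\le\alpha\log\big(1+H(X)+H(Z)\big)+(\alpha+1)\big(I(S;X)+I(S;Z)\big)+C.$$
\end{proposition}

\begin{proposition}[Typical sums have few representations]\label{sums}
Suppose that $E$ satisfies $(R_\alpha)$, and let $\beta>\alpha$. Let $S,S_1,S_2,\dots$ be independent and identically distributed in $E$, and put $T_j=S_1+\dots+S_j$. Then, for every $j\ge1$,
\begin{equation}\label{sums1}
H(S_1\mid T_j)\le\beta\log j+C.
\end{equation}
If $N$ is a random variable in $\Gamma$ independent of all of these, then
\begin{equation}\label{sums2}
H(S\mid S+N)\le\beta\log j+C+\frac1jH(N\mid N+T_j).
\end{equation}
\end{proposition}

The constants do not depend on the law of $S$. Taking $j=1+\lceil H(N)\rceil$ and $\beta=\alpha+1$ in \eqref{sums2} gives
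\begin{equation}\label{sums3}
H(S\mid S+N)\le C\log(2+H(N)).
\end{equation}

\begin{remark}
Several ingredients come from elsewhere. The first half of the proof of Proposition \ref{UP} is the argument behind Chang's lemma \cite{Ch}; see \cite{SY} for related results on popular differences. Conditioning on sums is a central device of Gowers, Green, Manners and Tao \cite{GGMT}. The step from \eqref{sums1} to \eqref{sums2} is a form of the Kaimanovich--Vershik inequality \cite{KV}. In proving Theorem \ref{logs} we also use the duality between multilinear and entropy inequalities \cite{CC}, and the principle that conditioning reduces pairwise correlations, as in \cite{RT}.
\end{remark}

\section{Supports and signal recovery}\label{applications}

As in \cite{IM}, the improved restriction estimates give lower bounds for supports. The argument of Donoho and Stark \cite{DS} then gives exact recovery.

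\begin{corollary}
Suppose that $E$ satisfies $(R_\alpha)$, and let $A\subset E$ be finite and nonempty. Put $\delta=c$ if $\alpha<2$, and $\delta=c(\log(2|A|))^{-C}$ otherwise.
\begin{itemize}
\item[i)] If $f\ne0$ has spectrum in $A$, then $\{f\ne0\}$ has measure at least $\delta$.
\item[ii)] Let $G$ be finite, and suppose that the frequencies in $A$ are unobserved. Then the observed Fourier coefficients distinguish all signals with fewer than $\delta|G|/2$ nonzero entries.
\end{itemize}
\end{corollary}

\begin{proof}
If $\{f\ne0\}$ has measure $\omega$, then $\|f\|_2\le\omega^{1/4}\|f\|_4$ by H\"older's inequality. Theorems \ref{lambda} and \ref{logs} with $q=4$ give i). For ii), apply i) to the difference of two signals with the same observed coefficients.
\end{proof}

\begin{remark}
Theorem \ref{lambda} also shows that a measure with spectrum in a $p$-Sidon set, $p<4/3$, has a density lying in $L^q$ for every finite $q$. One convolves the measure with an approximate identity of trigonometric polynomials and applies the $\Lambda(q)$ inequality.
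\end{remark}

\section{Proof of Theorems}\label{proofs}

\subsection{The uncertainty principle and typical sums}

\begin{proof}[Proof of Proposition \ref{UP}]
Let $\xi,\zeta$ be the laws of $X,Z$, let $h=1+H(X)+H(Z)$, and put
$$\rho(s)=\sum_x\sqrt{\xi(x)\zeta(x+s)}=\int_G\chi_sF_\xi\overline{F_\zeta}\in[0,1].$$
Let $\eta>0$, and suppose that the finite set $A=\{s\in E:\rho(s)\ge\eta\}$ is nonempty. Expanding the exponential and using \eqref{R}, we have $\int\exp(|D_A|^2/b^2)\le2$ with $b=C|A|^{1-1/(2\alpha)}$. The variational inequality for entropy and \eqref{hirschman} give
$$b^{-2}\int|D_A|^2|F_\xi|^2\le\int|F_\xi|^2\log|F_\xi|^2+\log2\le h.$$
By the Cauchy--Schwarz inequality, $\eta|A|\le\int|D_AF_\xi F_\zeta|\le b\sqrt h$. Hence $|A|\le C(h/\eta^2)^\alpha$. Summing over dyadic $\eta$, we obtain
$$\sum_{s\in E}\rho(s)^{2\alpha+2}\le Ch^\alpha.$$
Comparing the law of $S$ with the probability measure on $E$ proportional to $\rho^{2\alpha+2}$ yields
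\begin{equation}\label{crossentropy}
H(S)\le\alpha\log h+C-(2\alpha+2)\,\EE\log\rho(S).
\end{equation}

Let $\xi_s,\zeta_s$ be the laws of $X,Z$ given $S=s$, so that $\zeta_s(x+s)=\xi_s(x)$. By Jensen's inequality,
$$\log\rho(s)\ge\sum_x\xi_s(x)\log\frac{\sqrt{\xi(x)\zeta(x+s)}}{\xi_s(x)}=-\tfrac12D(\xi_s\|\xi)-\tfrac12D(\zeta_s\|\zeta).$$
Thus $-2\EE\log\rho(S)\le I(S;X)+I(S;Z)$, and we insert this in \eqref{crossentropy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sums}]
Let $u(j)=H(S_1\mid T_j)$. This function is nondecreasing by \eqref{noise}, and it is bounded by $H(S)$. So $u(j)-\beta\log j$ attains its maximum over the powers of two at some $k$. It suffices to bound this maximum. Write $U=u(2k)$. By the choice of $k$,
$$U-u(k)\le\beta\log2.$$

We apply Proposition \ref{UP} to $X=T_{k-1}$ and $Z=T_k$, conditionally on each value of $W=T_{2k}$. Here $T_0=0$. By independence and symmetry,
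$$H(S_k\mid W)=U,\qquad H(S_k\mid Z,W)=u(k),\qquad H(S_k\mid X,W)=u(k+1).$$
So $I(S_k;X\mid W)$ and $I(S_k;Z\mid W)$ are both at most $\beta\log2$. Also $H(X\mid W)+H(Z\mid W)\le2kU$. Averaging over $W$ and using the concavity of the logarithm, we get
$$U\le\alpha\log(1+2kU)+C\le\alpha\log k+\alpha\log(1+U)+C.$$
Since $\alpha\log(1+U)\le(1-\alpha/\beta)U+C$, it follows that $u(k)\le U\le\beta\log k+C$. This proves \eqref{sums1}.

For \eqref{sums2}, reveal $S_j,S_{j-1},\dots,S_1$ in turn. The chain rule and \eqref{noise} give
$$H(S_1,\dots,S_j\mid N+T_j)=\sum_{i=1}^jH(S_i\mid N+T_i)\ge jH(S\mid S+N).$$
Revealing $N$ first shows that the left side is at most $H(N\mid N+T_j)+ju(j)$. Now use \eqref{sums1}.
\end{proof}

\subsection{The case $\alpha<2$}
The idea is that an event of probability $\tau$ becomes typical among about $1/\tau$ independent samples. Proposition \ref{sums} charges a factor $\tau^{-\gamma/2}$ for this, which is integrable when $\gamma<2$.

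\begin{proof}[Proof of Theorem \ref{lambda}]
Fix a nonempty finite symmetric set $A\subset E$. For integers $k\ge1$, let $\Lambda_k$ be the maximum of $\|f\|_{2k}$ over all $f$ with spectrum in $A$ and $\|f\|_2=1$. Since $\Lambda_k\le|A|^{1/2}$, some integer $\ell$ maximizes $\Lambda_k/k^{\gamma/2}$. Put
$$\lambda=\Lambda_\ell\ge1,\qquad L=\ell+\log\lambda.$$
We shall prove that
\begin{equation}\label{goal}
\lambda\le CL^{\gamma/2}.
\end{equation}
This implies $\lambda\le C\ell^{\gamma/2}$. Hence $\Lambda_k\le Ck^{\gamma/2}$ for all $k$, uniformly in $A$, which is the theorem.

By the choice of $\ell$, we have $\Lambda_k\le\lambda k/\ell$ for $k\ge\ell$, and so $\Lambda_k\le\lambda k$ for all $k$. Let $f=\sum a(s)\chi_s$ attain $\Lambda_\ell$. Norms with even exponent do not decrease when coefficients are replaced by nonnegative majorants, so we may take $a\ge0$. Let $\psi_i$ be the coefficient sequence of $f^{\ell+i}/\|f^{\ell+i}\|_2$ for $i=0,1$, and define
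$$\nu=\tfrac12(\psi_0^2+\psi_1^2),\qquad\rho(s)=\sum_x\sqrt{\nu(x)\nu(x+s)}.$$
We have $\|f^\ell\|_2=\lambda^\ell$ and $\|f^{\ell+1}\|_2\ge\lambda^{\ell+1}$. Therefore
\begin{equation}\label{lambdarho}
\lambda\le\frac{\|f^{\ell+1}\|_2}{\|f^\ell\|_2}=\sum_{x,s}\psi_0(x)a(s)\psi_1(x+s)\le2\|\rho\|_{\ell^2(A)}.
\end{equation}
Since $\sqrt\nu\le\psi_0+\psi_1$, we also have
\begin{equation}\label{growth}
\|F_\nu\|_{2k}\le\Big(\frac{\Lambda_{k\ell}}\lambda\Big)^\ell+\Big(\frac{\Lambda_{k(\ell+1)}}\lambda\Big)^{\ell+1}\le k^\ell+(2k)^{\ell+1}\le(2k)^{3\ell}.
\end{equation}
Let $X,X_1,X_2,\dots$ be independent with law $\nu$. Let $N_k=X_1+\dots+X_k$, and denote its law by $\nu_k$.

\medskip
\emph{Step 1: an upper bound for entropy.} Fix $\beta\in(\alpha,\gamma)$. We claim that every random variable $S$ in $A$ independent of the $X_i$ satisfies
\begin{equation}\label{step1}
H(S\mid S+N_k)\le\beta\log(kL)+C.
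\end{equation}
Let $\mu$ be the law of $S$, let $S_i,T_j$ be as in Proposition \ref{sums}, and let $j\ge k$. By the chain rule, symmetry and \eqref{noise},
$$H\big((X_i,S_i)_{i\le2j}\mid N_{2j}+T_{2j}\big)=\sum_{i=1}^{2j}H(X_i,S_i\mid N_i+T_i)\ge jH(X_1\mid N_j+T_j).$$
By \eqref{multiplicity} and \eqref{growth}, the left side is at most
$$\log\int|F_\nu F_\mu|^{4j}\le4j\log\big(\|F_\nu\|_{8j}\|F_\mu\|_{8j}\big)\le4j\log\big((8j)^{3\ell}\cdot4j\lambda\big)\le CjL\log(2j).$$
Using \eqref{noise} again,
$$H(N_k\mid N_k+T_j)\le kH(X_1\mid N_j+T_j)\le CkL\log(2j).$$
Now apply \eqref{sums2} with the exponent $\beta'=(\alpha+\beta)/2$ and with $j=\lceil(kL)^{\beta/\beta'}\rceil$. The last term of \eqref{sums2} is then bounded, and \eqref{step1} follows.

\medskip
\emph{Step 2: making a rare shift typical.} For $s\in A$, put $R_s(x)=\nu(x+s)/\nu(x)$ if $0<\nu(x+s)\le\nu(x)$, and $R_s(x)=0$ otherwise. For $0<\tau\le1$, let $m_\tau(s)$ be the largest $m\ge0$ with $\PP(R_s(X)\ge m)\ge\tau$. Splitting the sum for $\rho(s)$ according to which of $\nu(x)$ and $\nu(x+s)$ is larger, we find
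\begin{equation}\label{quantile}
\rho(s)\le\EE\sqrt{R_s(X)}+\EE\sqrt{R_{-s}(X)}=\int_0^1\Big(\sqrt{m_\tau(s)}+\sqrt{m_\tau(-s)}\Big)\,d\tau.
\end{equation}

Fix a constant $B>11$ with $\beta\le(1-11/B)\gamma$. Fix $\tau$, and put $k=\lceil B/\tau\rceil$. We claim that, for each $s\in A$ with $m_\tau(s)>0$,
\begin{equation}\label{step2}
\PP\Big(\nu_k(N_k+s)\ge\frac{m_\tau(s)}{8B}\,\nu_k(N_k)\Big)\ge1-\frac{10}B.
\end{equation}
Choose $w:\Gamma\to[0,1]$ supported in $\{R_s\ge m_\tau(s)\}$ with $\EE w(X)=\tau$. On the support of $w$ we have $m_\tau(s)\nu(x)\le\nu(x+s)\le\nu(x)$. In particular $\EE w(X-s)\le\tau$. Since $w\le1$, for every $y\in\Gamma$,
$$\nu_k(y+s)\ge\sum_{x_1+\dots+x_k=y+s}\nu(x_1)\cdots\nu(x_k)\sum_{i=1}^k\frac{w(x_i-s)}{1+\sum_{i'\ne i}w(x_{i'}-s)}.$$
In the $i$th term, replace the variable $x_i$ by $x_i+s$. This gives
\begin{equation}\label{V}
\nu_k(y+s)\ge m_\tau(s)\,\EE\big[V\,1_{\{N_k=y\}}\big],\qquad V=\frac{\sum_{i=1}^kw(X_i)}{1+\sum_{i=1}^kw(X_i-s)}.
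\end{equation}
By Chebyshev's inequality, the numerator of $V$ is at least $k\tau/2$ except with probability $4/B$. By Markov's inequality, the denominator is at most $2Bk\tau$ except with probability $1/B$. So $\PP(V<1/(4B))\le5/B$. Hence, with probability at least $1-10/B$, we have $\PP(V\ge1/(4B)\mid N_k)\ge1/2$ and thus $\EE[V\mid N_k]\ge1/(8B)$. Together with \eqref{V}, this proves \eqref{step2}.

\medskip
\emph{Step 3: conclusion.} Let $M=\sum_{s\in A}m_\tau(s)$, and suppose that $M\ge8B^2$. Let $S$ have law $\mu=m_\tau/M$, independently of the $X_i$, and let $\omega$ be the law of $W=S+N_k$. By Markov's inequality, $\nu_k(W)\le B\omega(W)$ except with probability $1/B$. Combining this with \eqref{step2}, we see that with probability at least $1-11/B$,
$$\frac{\mu(S)\nu_k(N_k)}{\omega(W)}\le\frac{8B\,\nu_k(W)}{M\omega(W)}\le\frac{8B^2}M.$$
The left side is the conditional probability, given $W$, of the value taken by $S$. Therefore
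$$H(S\mid W)\ge(1-11/B)\log\frac M{8B^2}.$$
Comparing with \eqref{step1}, we obtain
$$\sum_{s\in A}m_\tau(s)\le C(L/\tau)^\gamma,$$
and this also holds if $M<8B^2$. Finally, \eqref{lambdarho}, \eqref{quantile} and Minkowski's inequality give
$$\lambda\le4\int_0^1\Big(\sum_{s\in A}m_\tau(s)\Big)^{1/2}d\tau\le CL^{\gamma/2}\int_0^1\tau^{-\gamma/2}\,d\tau.$$
Since $\gamma<2$, this proves \eqref{goal}.
\end{proof}

\subsection{The general case}
For real $n,h\ge0$, define
\begin{equation}\label{Mdef}
M(n,h)=2\log\sup\sum_{x,s}\sqrt{\xi(x)\mu(s)\zeta(x+s)}.
\end{equation}
The supremum is over probability measures on $\Gamma$ such that $\mu$ is supported on at most $e^n$ points of $E$, and each of $\xi,\zeta$ is supported on at most $e^h$ points. The function $M$ is nondecreasing in both variables. Our aim is to prove that
\begin{equation}\label{Mbound}
M(n,h)\le C\log(2h)\qquad(h\ge n\ge1).
\end{equation}

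We first rewrite $M$ in terms of entropy. Call a pair of random variables $(X,Z)$ \emph{$(n,h)$-admissible} if the laws $\xi,\mu,\zeta$ of $X$, $S=Z-X$ and $Z$ are as above. Since $E=-E$, this notion is symmetric in $X$ and $Z$. So is the quantity
$$\Phi(X,Z)=2H(X,Z)-H(X)-H(Z)-H(S)=H(S)-I(S;X)-I(S;Z).$$
Write $m(x,s)=\sqrt{\xi(x)\mu(s)\zeta(x+s)}$ and $\sigma=\sum m$. If $\pi$ is the law of $(X,S)$, then
\begin{equation}\label{gibbs}
\Phi(X,Z)=2\log\sigma-2D(\pi\|m/\sigma).
\end{equation}
Conversely, take any $\xi,\mu,\zeta$ as in \eqref{Mdef} with $\sigma>0$. Let $(X,S)$ have law $m/\sigma$, and put $Z=X+S$. This pair is admissible, and
$$2\log\sigma=2H(X,S)+\EE\log\big(\xi(X)\mu(S)\zeta(Z)\big)\le\Phi(X,Z).$$
Hence $M(n,h)$ is the supremum of $\Phi$ over the $(n,h)$-admissible pairs. In particular $0\le M(n,h)\le n$.

The next lemma makes $S$ nearly independent of $X$. The one after it uses this near independence to reduce the support of $S$.

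\begin{lemma}\label{walk}
Let $J\ge1$ be an integer, and let $\Delta=M(n,h+n)-M(n,h)$. There is an $(n,h+n)$-admissible pair $(X,X+S)$ with
$$I(S;X)\le\frac{h+1}J,\qquad\Phi(X,X+S)\ge M(n,h)-2J\Delta-3.$$
\end{lemma}

\begin{proof}
Choose an $(n,h)$-admissible pair with $\Phi\ge M(n,h)-1/J$. Let $(V_i)_{i\in\mathbb Z}$ be the Markov chain in which every pair $(V_{2i},V_{2i\pm1})$ has the law of this pair. The law of the chain is invariant under shifting the index by $2$. Put $S=V_{-1}-V_0$. We shall take $X=V_j$ for a suitable $j$.

Let $j\ge0$. The pair $(V_0,V_{-1})$ remains $(n,h)$-admissible after conditioning on any value of $V_j$. Also $I(V_0,V_{-1};V_j)=I(V_0;V_j)$. Averaging the conditional values of $\Phi$ therefore gives
$$\Phi(V_0,V_{-1})-I(V_0;V_j)+I(V_{-1};V_j)+I(S;V_j)\le M(n,h).$$
Since $I(V_{-1};V_j)\ge I(V_{-2};V_j)=I(V_0;V_{j+2})$, we obtain
$$I(S;V_j)\le I(V_0;V_j)-I(V_0;V_{j+2})+1/J.$$
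Sum over $j=0,2,\dots,2J-2$ and use $H(V_0)\le h$. For one of these $j$ we get $I(S;V_j)\le(h+1)/J$.

It remains to bound $\Phi(V_j,V_j+S)$ from below. Fix $i\ge0$, and write $a=V_i$, $b=V_{i+1}$, $a'=a+S$ and $b'=b+S$. From the definition of $\Phi$,
\begin{align*}
&\Phi(b,b')+\Phi(a',b')-\Phi(a,a')-\Phi(a,b)\\
&\qquad=2\big[H(b,b')+H(a',b')-H(b')\big]-2\big[H(a,a')+H(a,b)-H(a)\big].
\end{align*}
By submodularity, the first bracket is at least $H(b,a',b')=H(a,b,S)$. The second bracket equals $H(a,b,S)$, because $S$ and $b$ are independent given $a$. So the whole expression is nonnegative. The pair $(a',b')$ is $(n,h+n)$-admissible, and $\Phi(a,b)\ge M(n,h)-1/J$. Hence
$$\Phi(V_{i+1},V_{i+1}+S)\ge\Phi(V_i,V_i+S)-\Delta-1/J.$$
We start from $\Phi(V_0,V_0+S)\ge M(n,h)-1/J$ and apply this at most $2J$ times.
\end{proof}

\begin{lemma}\label{shrink}
There is a constant $C_0\ge1$ with the following property. Let $h\ge n\ge1$, and let $(X,Z)$ be an $(n,h)$-admissible pair with $S=Z-X$. Suppose that $I(S;X)\le\theta$ and $\Phi(X,Z)\ge M(n,h)-\delta$. Then
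$$M(n',h)\ge M(n,h)-3\delta-C,\qquad\text{where }n'=C_0(1+\theta+\log h).$$
\end{lemma}

\begin{proof}
We keep the notation of \eqref{gibbs}. Since $2\log\sigma\le M(n,h)$, that identity gives
\begin{equation}\label{near}
2\log\sigma\ge M(n,h)-\delta,\qquad D(\pi\|m/\sigma)\le\delta/2.
\end{equation}
The positive part of $\log\frac{\pi(X,S)}{\xi(X)\mu(S)}$ has expectation at most $\theta+1$. So, with $T=e^{10(\theta+1)}$,
\begin{equation}\label{density}
\PP\big(\pi(X,S)>T\xi(X)\mu(S)\big)\le\tfrac1{10}.
\end{equation}

\emph{Step 1: nearly multiplicative weights.} Let $Y_1,Y_2,\dots$ be independent with law $\nu=(\xi+\mu)/2$, and note that $H(\nu)\le h+1$. Let $N_k=Y_1+\dots+Y_k$ have law $\nu_k$. The quantities
$$I(Y_1;Y_2\mid N_k)=H(Y_1\mid N_k)-H(Y_1\mid N_{k-1}),\qquad k\ge3,$$
have sum at most $h+1$. Put $k_0=\lceil3200T^2(h+1)\rceil$, and fix $3\le k\le k_0+2$ with $I(Y_1;Y_2\mid N_k)\le1/(3200T^2)$. For $w$ in the support of $\nu_k$, define
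$$y_w(v)=\frac{\nu_{k-1}(w-v)}{\nu_k(w)},\qquad y'_w(v)=\frac{\nu_{k-2}(w-v)}{\nu_k(w)}.$$
Given $N_k=w$, the law of $Y_1$ is $\nu(v)y_w(v)$, and the law of $(Y_1,Y_2)$ is $\nu(v)\nu(v')y'_w(v+v')$. In particular,
\begin{equation}\label{masses}
\sum_x\xi(x)y_w(x)\le2,\qquad\sum_s\mu(s)y_w(s)\le2.
\end{equation}

Call $(v,v',w)$ \emph{bad} if $y'_w(v+v')>2y_w(v)y_w(v')$. Let $P$ be the law of $(Y_1,Y_2,N_k)$, and let $Q$ be the law obtained from it by making the first two coordinates independent given the third. On bad triples $P>2Q$. By Pinsker's inequality,
$$P(\text{bad})\le2\big(P(\text{bad})-Q(\text{bad})\big)\le\sqrt{2I(Y_1;Y_2\mid N_k)}\le\frac1{40T}.$$
Now let $N$ have law $\nu_{k-2}$, independently of $(X,S)$, and put $W=X+S+N$. Outside the event in \eqref{density}, the law of $(X,S,W)$ is pointwise at most $4TP$. Hence $(X,S,W)$ is bad with probability at most $1/5$.

\medskip
\emph{Step 2: a small set of frequencies.} Define
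$$A_w=\{s:\mu(s)y_w(s)\ge2e^{-n'}\}\subset E.$$
By \eqref{masses}, $|A_w|\le e^{n'}$. Let $\omega$ be the law of $S+N$. If $(X,S,W)$ is not bad, then
$$\mu(S)y_W(S)\ge\frac{\mu(S)y'_W(X+S)}{2y_W(X)}=\frac12\cdot\frac{\mu(S)\nu_{k-2}(N)}{\omega(S+N)}\cdot\frac{\omega(S+N)}{\nu_{k-1}(S+N)}.$$
By Markov's inequality, the last factor is at least $1/10$ except with probability $1/10$. The middle factor is the conditional probability, given $S+N$, of the value taken by $S$. It is therefore at least $e^{-10H(S\mid S+N)}$ except with probability $1/10$. Since $H(N)\le k_0(h+1)$, inequality \eqref{sums3} gives
$$H(S\mid S+N)\le C(1+\theta+\log h).$$
Let $\mathcal G$ be the set of triples $(x,s,w)$ that are not bad and satisfy $s\in A_w$. If $C_0$ is large enough, we conclude that $\PP((X,S,W)\in\mathcal G)\ge1/2$.

\medskip
\emph{Step 3: conclusion.} Consider the probability measure
$$P^*(x,s,w)=\sigma^{-1}m(x,s)\nu_{k-2}(w-x-s).$$
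By \eqref{near}, the law of $(X,S,W)$ has relative entropy at most $\delta/2$ with respect to $P^*$. Data processing, applied to the indicator of $\mathcal G$, gives $\frac12\log(1/P^*(\mathcal G))\le\delta/2+\log2$. So $P^*(\mathcal G)\ge e^{-\delta}/4$. On the other hand,
\begin{align*}
\sigma P^*(\mathcal G)&=\sum_{(x,s,w)\in\mathcal G}\nu_k(w)\,m(x,s)\,y'_w(x+s)\\
&\le\sqrt2\sum_w\nu_k(w)\sum_{x}\sum_{s\in A_w}\sqrt{(\xi y_w)(x)\,(\mu y_w)(s)\,(\zeta y'_w)(x+s)}\\
&\le2\sqrt2\,e^{M(n',h)/2}\sum_w\nu_k(w)\Big(\sum_z\zeta(z)y'_w(z)\Big)^{1/2},
\end{align*}
by \eqref{Mdef} and \eqref{masses}. The last sum over $w$ is at most $1$ by the Cauchy--Schwarz inequality, because $\sum_w\nu_k(w)y'_w(z)\le1$ for every $z$. Thus $M(n',h)\ge2\log\sigma-2\delta-C$, and \eqref{near} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{logs}]
Put $B=6C_0$, and for $n\ge1$ let
$$\Theta(n)=\max_{h\ge n}\big(M(n,h)-B\log h\big).$$
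The maximum exists because $M(n,h)$ is bounded by $n$ and depends on $h$ only through $\lfloor e^h\rfloor$. We have $\Theta(n)\le B$ for $n\le B$. We claim that
\begin{equation}\label{recursion}
\Theta(n)\le\max\{B,\ \Theta(n/2)+C\}\qquad(n\ge B).
\end{equation}

Let $h$ attain the maximum. If $\log(2h)\ge n/B$, then $\Theta(n)\le n-B\log h\le B$. So suppose that $\log(2h)<n/B$. By maximality,
$$\Delta=M(n,h+n)-M(n,h)\le Bn/h\le B.$$
Apply Lemma \ref{walk} with $J=\lceil B(h+1)/n\rceil\le3Bh/n$. We obtain an $(n,h+n)$-admissible pair with $I(S;X)\le n/B$ and
$$\Phi(X,X+S)\ge M(n,h)-6B^2-3\ge M(n,h+n)-C.$$
Now apply Lemma \ref{shrink} with $h+n$ in place of $h$ and with $\theta=n/B$. Here
$$n'\le C_0\big(1+n/B+\log(2h)\big)\le3C_0n/B=n/2.$$
Hence $M(n/2,h+n)\ge M(n,h)-C$. Since $h+n\le2h$, this proves \eqref{recursion}. Iterating gives $\Theta(n)\le C\log(2n)$, and \eqref{Mbound} follows.

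To prove i), normalize $\|g_1\|_2=\|g_2\|_2=1$, and put $\xi(x)=|\widehat{g_1}(-x)|^2$ and $\zeta(z)=|\widehat{g_2}(z)|^2$. Then
$$|\widehat{g_1g_2}(s)|\le\sum_x\sqrt{\xi(x)\zeta(x+s)},$$
and the right side is nonzero for at most $m^2$ values of $s$. By duality in $\ell^2(E)$, the norm in i) is at most $e^{M(h,h)/2}$ with $h=2\log m$. Now use \eqref{Mbound}.

To prove ii), let $k\ge1$, and apply i) to $g_1=f^k$ and $g_2=\overline{f^{k-1}}$. Each has at most $|A|^k$ terms, so
$$\|f^k\|_2^2=\int_G g_1g_2\overline f\le\|\widehat{g_1g_2}\|_{\ell^2(E)}\|f\|_2\le C\big(2k\log(2|A|)\big)^C\|f^k\|_2\|f^{k-1}\|_2\|f\|_2.$$
By induction on $k$, we get $\|f\|_{2k}\le C(2k\log(2|A|))^C\|f\|_2$. Taking $k=\lceil q/2\rceil$ completes the proof.
\end{proof}

\end{document}
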